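\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

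\begin{document}

\title[Landau damping for a weakly collisional plasma]
{Landau damping and enhanced dissipation for a weakly collisional fully ionized plasma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-species Vlasov-Maxwell-Landau system with Coulomb collisions
on $\T^3$ when the collision frequency $\nu$ is small. Perturbations of a
Maxwellian of size $\eps_0\nu^{1/3}$, in a Sobolev space with polynomial
velocity weights, are shown to give global solutions. The nonconstant part of
the electromagnetic field, light waves included, is Landau damped uniformly
in $\nu$. The plasma becomes spatially homogeneous on the time scale
$\nu^{-1/3}$ and reaches equilibrium on the time scale $\nu^{-1}$. The proof
rests on a space-time estimate in which velocity averaging recovers exactly
the regularity lost by the electromagnetic field.
\end{abstract}

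\maketitle

\section{Introduction}

\subsection{Kinetic equations for a weakly collisional plasma}

In a hot plasma the self-consistent field acts much faster than collisions.
The densities $F_q(t,x,v)\ge0$ of the particles with charge $q=\pm1$ then
solve the Vlasov-Maxwell-Landau system
\begin{equation}\label{VML}
\begin{split}
&\pa_tF_q+v\cdot\na_xF_q+q(E+v\times B)\cdot\na_vF_q=\nu Q(F_++F_-,F_q),\\
&\pa_tE-\na_x\times B=-\int v(F_+-F_-)\,dv,\qquad \pa_tB+\na_x\times E=0,\\
&\na_x\cdot E=\int(F_+-F_-)\,dv,\qquad \na_x\cdot B=0,
\end{split}
\end{equation}
with $0<\nu\ll1$. Here $v\in\R^3$, and $x\in\T^3=(\R/2\pi\Z)^3$, whose measure
is normalized to one. The other physical constants equal one, as in
\cite{Du}. The Landau operator for the Coulomb potential is
\begin{gather*}
Q(f,g)=\na_v\cdot(A[f]\na_vg-b[f]g)=A[f]:\na_v^2g+8\pi fg,\\
A[f]=\frac1{|v|}\Big(I-\frac{v\otimes v}{|v|^2}\Big)*f,\qquad
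b[f]=\na_v\cdot A[f]=-\frac{2v}{|v|^3}*f .
\end{gather*}
We write $\bar f$ for the average of $f$ in $x$, and $f_{\ne}=f-\bar f$.
Initial data $(F_0,E_0,B_0)$ are called \emph{admissible} if they satisfy the
last line of \eqref{VML} and
\[
F_{0,q}\ge0,\qquad \iint F_{0,q}\,dxdv=1,\qquad \bar B_0=0 .
\]
The masses, $\bar B$, the total momentum and the total energy are conserved.
The expected final state is therefore the Maxwellian $M_\infty$ of unit mass
such that
\begin{align*}
2\int vM_\infty&=\iint v(F_{0,+}+F_{0,-})+\int E_0\times B_0,\\
2\int|v|^2M_\infty&=\iint|v|^2(F_{0,+}+F_{0,-})+\int(|E_0|^2+|B_0|^2).
\end{align*}
Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. Our aim is to prove stability of $\mu$
under perturbations much larger than $\nu$, with damping of the field that
does not deteriorate as $\nu\to0$.

\subsection{Reformulation}

The mean field $\bar E(t)$ shakes the two species in opposite directions. We
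follow this motion by setting
\[
w'=\bar E-\nu w,\quad w(0)=0,\qquad G_q(t,x,v)=F_q(t,x,v+qw(t)).
\]
For pairs $f=(f_+,f_-)$, $g=(g_+,g_-)$ and a field $K=(K^E,K^B)$, define
\begin{gather*}
\CQ(f,g)_q=Q\big(f_q+f_{-q}(\cdot+2qw),g_q\big),\qquad
\sF[K]=K^E+(v+qw)\times K^B,\\
\rho[g]=\sum_qq\int g_q\,dv,\qquad j[g]=\sum_qq\int(v+qw)g_q\,dv .
\end{gather*}
In equations for pairs, $q$ acts as ${\rm diag}(1,-1)$, and a scalar function
stands for the pair with equal components. With $K=(E_{\ne},B)$,
\[
\pa_tG+(v+qw)\cdot\na_xG+q(\sF[K]+\nu w)\cdot\na_vG=\nu\CQ(G,G).
\]

Let $M(t,v)$ be the Maxwellian with the same mass, momentum and energy as
$(\bar G_++\bar G_-)/2$, and put $G=M+g$. The macro projection $Pf$ is the
$x$-independent pair $(c_q+c'\cdot v+c''|v|^2)M$ that has the same six moments
\[
\iint f_+,\quad\iint f_-,\quad\iint v(f_++f_-),\quad\iint|v|^2(f_++f_-)
\]
as $f$. Then $Pg=P\pa_tg=0$ and $P\pa_tM=\pa_tM$. Since $Q(M,M)=0$,
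\[
\CQ(M,M)-qw\cdot\na_vM=w\cdot\psi,\qquad
\psi_q=2q\int_0^1Q\big(\na M(\cdot+2\theta qw),M\big)d\theta-q\na M .
\]
Consider the following system for $U=(g,K,z)$, where $\bar K=0$ and
$z=(z_1,z_2)\in\R^6$:
\begin{equation}\label{L}
\left\{\begin{aligned}
&\pa_tg+(v+qw)\cdot\na_xg+q\sF[K]\cdot\na_vM\\
&\qquad=\nu(I-P)\{\CQ(M,g)+\CQ(g,M)+z_1\cdot\psi-qw\cdot\na_vg\}+S,\\
&\pa_tK^E-\na_x\times K^B+j[g]_{\ne}=J_1,\qquad
 \pa_tK^B+\na_x\times K^E=J_2,\\
&z_1'=z_2-\nu z_1+r_1,\qquad z_2'=-2z_1-\overline{j[g]}+r_2,\\
&\na_x\cdot K^E=\rho[g],\qquad\na_x\cdot K^B=0,\qquad Pg=0 .
\end{aligned}\right.
\end{equation}
Applying $I-P$ to the equation for $G$ shows that a solution of \eqref{VML}
solves \eqref{L} with $z=(w,\bar E)$, $J=0$, $r=0$ and $S=\CN(U,U)$, where
\begin{equation}\label{N}
\CN(U_1,U_2)=(I-P)\{\nu\CQ(g_1,g_2)-q\sF[K_1]\cdot\na_vg_2\}.
\end{equation}
We always regard $w$ and $M$ as given coefficients, so that \eqref{L} is
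linear and $\CN$ is bilinear. They will be continuous in time and satisfy
\begin{equation}\label{H0}
\sup_t\big(|w|+{\rm dist}(M,\mu)\big)+\nu\int|w|\,dt\le\nu^{1/3}.
\end{equation}
The distance between Maxwellians is measured by their mean velocities and
temperatures.

\subsection{Weights and norms}

Set
\[
|f|_m=\|\jb v^mf\|_{L^2_v},\qquad
|f|_{D,m}^2=\int\jb v^{2m-3}\big(|f|^2+|\na_vf|^2+|v\times\na_vf|^2\big)dv .
\]
Their $L^2_x$ norms are $\|f\|_m$ and $\|f\|_{D,m}$. On a bounded time interval
$I=[t_1,t_2]\subset[0,\infty)$, the $L^p_t$ norm of $\|f(t)\|_m$ is
$\|f\|_{p,m}$. For distributions and their sources we use
\begin{align*}
\|g\|_{\CE_m}&=\|g\|_{\infty,m}+\Big(\nu\int_I\|g\|_{D,m}^2dt\Big)^{1/2},\\
\|S\|_{\CS_m}&=\inf\big\{\|S_0\|_{1,m}+\nu^{-1/2}\|(S_1,R)\|_{2,m+3/2}:\
S=S_0+S_1+\na_v\cdot R\big\}.
\end{align*}
For a function $y(t)$ and $k\in\Z^3\setminus\{0\}$, put
\[
\|y\|_{[k]}=\|y\|_{L^\infty}+|k|^{-1/2}\|y\|_{L^2},\qquad
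\|y\|_{(k)}=\inf_{y=y_1+y_2}\big(\|y_1\|_{L^1}+|k|^{1/2}\|y_2\|_{L^2}\big).
\]
These norms are paired by
\begin{equation}\label{dual}
\int_I\Big|\iint\jb v^{2m}Sg\Big|dt\lesssim\|S\|_{\CS_m}\|g\|_{\CE_m},\qquad
\int_I|y\tilde y|\,dt\le\|y\|_{[k]}\|\tilde y\|_{(k)} .
\end{equation}
With a subscript $k$ for the Fourier coefficient in $x$, define
\begin{gather*}
\|K\|_{\CK}^2=\sum_{k\ne0}\|K_k\|_{[k]}^2,\qquad
\|J\|_{\CJ}^2=\sum_{k\ne0}\|J_k\|_{(k)}^2,\qquad
\|z\|_{\CZ}=\|z\|_{L^\infty}+\nu^{1/2}\|z\|_{L^2},\\
\tn U_m=\|g\|_{\CE_m}+\|K\|_{\CK}+\|z\|_{\CZ}.
\end{gather*}
Finally let $Y=t\na_x+\na_v$ and
$\omega g=\jb{\nu t}\bar g+\jb{\nu^{1/3}t}g_{\ne}$. Phase mixing and decay are
measured by
\begin{gather*}
\|g\|_{X_n}=\sum_{|\al|+|\be|\le n}\|\omega^n\pa^\al Y^\be g\|_{\CE_n},\qquad
\|S\|_{X_n'}=\sum_{|\al|+|\be|\le n}\|\omega^n\pa^\al Y^\be S\|_{\CS_n},\\
\|U\|_{X_n}=\|g\|_{X_n}+\|\jb t^n\jb{\na_x}^nK\|_{\CK}+\|\jb{\nu t}^nz\|_{\CZ}.
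\end{gather*}

\subsection{Main result}

\begin{theorem}\label{main}
For every integer $s\ge4$ there are an integer $N$ and positive constants
$\eps_0,\nu_0,C$ with the following property. Let $0<\nu\le\nu_0$, and let the
data be admissible with
\[
\eps:=\sum_{|\al|+|\be|\le N}\|\pa_x^\al\pa_v^\be(F_0-\mu)\|_N
+\|(E_0,B_0)\|_{H^N}\le\eps_0\nu^{1/3}.
\]
Then \eqref{VML} has a global solution with $F_\pm\ge0$, unique in the class
of Lemma \ref{local}. For all $t\ge0$,
\begin{align}
\|(E-\bar E,B)(t)\|_{H^s}&\le C\eps\jb t^{-s},\label{m1}\\
\|\jb v^s(F-\bar F)(t)\|_{H^s_xL^2_v}&\le C\eps\jb{\nu^{1/3}t}^{-s},\label{m2}\\
|\bar F(t)-M_\infty|_s+|\bar E(t)|&\le C\eps\jb{\nu t}^{-s}.\label{m3}
\end{align}
\end{theorem}

\begin{remark}
We comment on the content and the limits of the theorem.
\begin{itemize}
\item[(a)] No constant depends on $\nu$. Estimate \eqref{m1} is nonlinear
Landau damping of both the longitudinal and the transverse field, and
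\eqref{m2} is enhanced dissipation.
\item[(b)] The perturbation needs neither Gaussian decay nor any symmetry. The
mean current and the mean electric field need not vanish.
\item[(c)] For the electrostatic Vlasov-Poisson-Landau system, Zhao and Zi
\cite{ZZ2} find norm inflation for data exceeding $\nu^{1/3}$ by a
logarithmic factor. We do not prove optimality of the exponent for
\eqref{VML}, and we do not track the size of $N$.
\item[(d)] Light waves are damped by particles that move with their phase
velocity. Such particles exist because transport in \eqref{VML} is Newtonian.
The theorem says nothing about the relativistic system, or about a nonzero
mean magnetic field.
\end{itemize}
\end{remark}

We now place the result among earlier ones. At fixed collision frequency, the
perturbation theory goes back to Guo's work on the Landau equation
\cite{G02}, the Vlasov-Maxwell-Boltzmann system \cite{G03} and the
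Vlasov-Poisson-Landau system \cite{G12}, and to Strain and Guo \cite{SG} in
the relativistic case. Duan \cite{Du} constructed global solutions of
\eqref{VML} near $\mu$ in $\R^3$ for $\nu=1$; see also Wang \cite{Wa}. In
these works collisions absorb the nonlinear terms and produce all the decay.
Already in the electrostatic case this gives the condition $\eps\ll\nu$, as
explained in \cite{CLN}.

Without collisions, Mouhot and Villani \cite{MV} proved nonlinear Landau
damping for the Vlasov-Poisson system on the torus; see also \cite{BMM}. For
small $\nu$ and Sobolev data of size $\nu^{1/3}$, uniform damping and enhanced
dissipation are due to Bedrossian \cite{Be} for Fokker-Planck collisions and
to Chaturvedi, Luk and Nguyen \cite{CLN} for Landau collisions. Other
regularity classes are treated in \cite{BZZ,ZZ1}. The paper \cite{CLN} is the
closest to ours. It concerns one species, an electrostatic field and
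Gaussian-weighted perturbations, and it gives an explicit number of
derivatives and stretched exponential rates. With Maxwell's equations, linear
damping in $\R^3$ is analyzed by Han-Kwan, Nguyen and Rousset \cite{HNR}. To
our knowledge, Theorem \ref{main} is the first result on nonlinear Landau
damping or enhanced dissipation for the Vlasov-Maxwell-Landau system.

\subsection{Difficulty and idea in the proof}

Three difficulties are absent from \cite{CLN}.
\begin{itemize}
\item A light wave with wave number $k$ is damped only at the rate $|k|^{-1}$.
This is a collisionless counterpart of the regularity loss in \cite{Du}. The
weight $\jb{k,kt}$ of the electrostatic theory cannot be propagated without
loss.
\item The magnetic force grows in $v$, while the dissipation degenerates.
\item The mean field oscillates with amplitude $\eps\gg\nu$ for a time
$\nu^{-1}$, and it is not Landau damped.
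\end{itemize}
The oscillating frames, a familiar device in laser-plasma physics, remove the
third difficulty. For the other two we separate decay from stability.

Decay is proved with a free loss of derivatives and weights
(Theorem \ref{decay}). With such losses the nonlinearity is bounded uniformly
in $\nu$, so finitely many iterations give an approximate solution whose error
is any prescribed power of $\eps$.

Stability of that solution is proved with no loss of derivatives, but with a
loss of powers of $\nu$ (Theorem \ref{stab}). The weak damping controls $K$
only in $L^2_tH^{-1/2}_x$, and it requires currents in $L^2_tH^{1/2}_x$. An
explicit approximate solution of the adjoint equation shows that the map from
field to current gains this full derivative, even through a phase-mixed
background. The background contributes $O(\eps\nu^{-1/3})$ to the norm of that
map, which explains the exponent.

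Several ingredients are borrowed. The use of $Y$ with the Landau operator is
from \cite{CLN}, and the estimate of echo kernels by Schur's test is as in
\cite{BMM}. Space-time field estimates appear in \cite{ZZ1}. High-order
approximation followed by a cruder stability estimate is a standard strategy
in fluid mechanics; see \cite{Gr,CWZ}. The splitting in Lemma \ref{mean}
follows \cite{Ca,CM}.

Section \ref{s2} contains the collision estimates and the analysis of the mean
mode. Section \ref{s3} treats the linear problems, and Section \ref{s4} proves
Theorem \ref{main}.

\subsection{Notations}

We write $\jb y=(1+|y|^2)^{1/2}$ and $\pa^\al=\pa_x^\al$. The constants $C$,
$\kappa>0$ and those implicit in $\lesssim$ may depend on weight and regularity
indices. They never depend on $\nu$, the time interval or the Fourier modes.
Only finitely many indices occur for a given $s$, and $\nu$ is small in terms
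of them. Throughout, $t_0=\nu^{-1/12}$. Energy identities are justified by
mollifying in $x$ and cutting off radially in $v$.

\section{Preliminary}\label{s2}

\subsection{Basic estimates on the collision operator}

Let
\[
(\CL h)_q=2Q(\mu,h_q)+Q(h_++h_-,\mu),\qquad
|p|_\sigma^2=\jb v^{-3}(|p|^2+|v\times p|^2).
\]
We use two known facts, from \cite{DL,G02} and, for two species, \cite{G12};
they are collected in \cite[Lemma 2.1]{Du}. First,
$A[\mu]p\cdot p\sim|p|_\sigma^2$. Second, if $P_\mu$ denotes $P$ for $M=\mu$,
\begin{equation}\label{guo}
-\sum_q\int(\CL h)_qh_q\,\mu^{-1}dv\ge\kappa\,|\mu^{-1/2}(I-P_\mu)h|_{-1/2}^2 .
\end{equation}

\begin{lemma}\label{coll}
For $m\ge0$, we have $Q(f,g)=\na_v\cdot R$ with
\begin{equation}\label{c1}
|R|_m\lesssim|f|_4|g|_{D,m+3/2},
\end{equation}
and $|Q(f,M)|_m\lesssim|f|_4$. For $m\ge6$ there is an indicator function
$\chi$ of a ball such that
\begin{gather}
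\Big|\int\jb v^{2m}Q(f,h)h\,dv\Big|\lesssim|f|_4|h|_{D,m}^2,\label{c2}\\
\int\jb v^{2m}Q(\mu,h)h\,dv\le-\kappa|h|_{D,m}^2+C|\chi h|_0^2 .\label{c3}
\end{gather}
Inequality \eqref{c3} also holds with $\CL h$ in place of $Q(\mu,h)$.
\end{lemma}

\begin{proof}
We have
\[
|A[f]p\cdot p|\le\int\frac{|(v-v_*)\times p|^2}{|v-v_*|^3}|f(v_*)|\,dv_* .
\]
Where $|v|\ge1$ and $|v_*|\le|v|/2$, the fraction is at most
$C\jb{v_*}^2|p|_\sigma^2$. Elsewhere it is at most
$C\jb v^{-3}\jb{v_*}^3|p|^2|v-v_*|^{-1}$. By the Cauchy-Schwarz inequality,
\[
|A[f]p\cdot p'|\lesssim|f|_4|p|_\sigma|p'|_\sigma .
\]
Next,
$\jb v^2|b[f]|\lesssim\|f\|_{L^1}+|v|^{-2}*(\jb v^2|f|)$. The
Hardy-Littlewood-Sobolev inequality bounds this by $|f|_4$ in $L^\infty+L^6$.
Since $H^1\subset L^3$, \eqref{c1} follows. The bound for $Q(f,M)$ follows from
the nondivergence form of $Q$.

With $W=\jb v^{2m}$, integration by parts gives
\[
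\int WQ(f,h)h=-\int WA\na h\cdot\na h-\int hA\na h\cdot\na W
+\int\Big(\frac12b\cdot\na W+4\pi Wf\Big)h^2 .
\]
Here $|\na W|_\sigma\lesssim\jb v^{-5/2}W$, and
$\|\jb v^{m-3/2}h\|_{L^2\cap L^6}\lesssim|h|_{D,m}$. This proves \eqref{c2}.

For $f=\mu$ the first term is coercive, and
$b[\mu]\cdot\na W=-A[\mu]v\cdot\na W\le-\kappa\jb v^{-3}W$ for $|v|\ge1$.
After Young's inequality the other terms cost $C|h|_{m-5/2}^2$. The extra term
in $\CL$ costs $C|h|_4^2$. Both costs are absorbed outside a large ball.
\end{proof}

We also note that $Pf$ and $P\na_v\cdot R$, with any number of derivatives and
weights, are bounded by $|\bar f|_4$ and $|\bar R|_4$ respectively. In
particular $P$ is bounded on $\CS_m$ for $m\ge4$.

\subsection{Structure of the mean mode}

For $w=0$ and $M=\mu$, the identity $Q(\na\mu,\mu)=-Q(\mu,\na\mu)$ shows that
$\psi$ equals
\[
\psi^0=\CL(qv\mu)+qv\mu .
\]
Under \eqref{H0}, $|\psi-\psi^0|_m\lesssim\nu^{1/3}$. Put
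$j_0[h]=\int v(h_+-h_-)\,dv$.

\begin{lemma}\label{mean}
Let $h(t,v)\in\CE_6$ and $z(t)$ satisfy $P_\mu h=0$ and
\[
\pa_th=\nu\CL h+\nu z_1\cdot\psi^0+S,\quad z_1'=z_2-\nu z_1+r_1,\quad
z_2'=-2z_1-j_0[h]+r_2 .
\]
Then
\[
\nu^{1/2}\|h\|_{2,0}+\|z\|_{\CZ}\lesssim
\sR:=|h(t_1)|_6+|z(t_1)|+\|S\|_{\CS_6}+\nu^{-1/2}\|r\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Let $\|\cdot\|_\natural$ be the norm of $L^1_t+\nu^{1/2}L^2_t$. The function
$f=h+qz_1\cdot v\mu$ satisfies $P_\mu f=0$ and, with $j=j_0[f]$ and
$\tilde S=S+qr_1\cdot v\mu$,
\[
\pa_tf=\nu\CL f+qz_2\cdot v\mu+\tilde S,\qquad z_2'=-j+r_2 .
\]
Observe that $j_0[\CL f]=4\int b[\mu](f_+-f_-)\,dv=O(|f|_0)$.

For a large $C_1$, let $f^1$ solve
$\pa_tf^1=\nu(\CL-C_1\chi)f^1+\tilde S$ with $f^1(t_1)=f(t_1)$. By \eqref{c3},
$\|f^1\|_{\CE_6}\lesssim\sR$. Hence $p=j_0[f^1]/2$ satisfies
$\|p\|_{\CZ}+\|p'\|_\natural\lesssim\sR$. Set $f^2=f-f^1+qp\cdot v\mu$. Then
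$j_0[f^2]=j$, $P_\mu f^2=-P_\mu f^1$, and
\[
\pa_tf^2=\nu\CL f^2+qz_2\cdot v\mu
+\{\nu C_1\chi f^1+qp'\cdot v\mu-\nu\CL(qp\cdot v\mu)\}.
\]
The datum and the sources lie in $L^2(\mu^{-1})$ with any polynomial weight.
By uniqueness in $\CE_6$, $f^2$ is the solution in $L^2(\mu^{-1})$. Test with
$f^2/\mu$ and add the equation for $|z_2|^2/2$. The terms $z_2\cdot j$ cancel.
By \eqref{guo}, the quantity
\[
\Xi=\|\mu^{-1/2}f^2\|_{\infty,0}+\|z_2\|_{L^\infty}
+\nu^{1/2}\|\mu^{-1/2}f^2\|_{2,-1/2}
\]
obeys $\Xi^2\lesssim\sR^2+\sR\,\nu^{1/2}\|z_2\|_{L^2}$.

Next, $j'=2z_2+y$ with $\|y\|_\natural\lesssim\sR+\Xi$. Integrating
\[
\nu(j\cdot z_2)'=\nu\big(2|z_2|^2+y\cdot z_2-|j|^2+j\cdot r_2\big)
\]
gives $\nu^{1/2}\|z_2\|_{L^2}\lesssim\sR+\Xi$. Thus $\Xi\lesssim\sR$. Finally,
\[
(z_1-j/2)'+\nu(z_1-j/2)=r_1-y/2-\nu j/2,
\]
and the right side is $O(\sR)$ in $\|\cdot\|_\natural$. This bounds
$\|z_1\|_{\CZ}$, and then $h=f-qz_1\cdot v\mu$.
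\end{proof}

\section{Linearized analysis}\label{s3}

In this section \eqref{H0} is assumed, and $\sigma=2A[\mu]$.

\subsection{Velocity averages}

For $\varphi(t,v)$ let
$[\varphi]=\sum_{|\be|\le4}\sup_{t,v}\jb v^{-1}|\pa_v^\be\varphi|$.

\begin{lemma}\label{avg}
Let $k,l\in\Z^3$ with $k\ne0$ and $k\ne l$, and fix $q$. Suppose that
$h(t,v)\in\CE_{21}$ solves
\begin{multline*}
\pa_th+ik\cdot(v+qw)h-\nu\na_v\cdot(\sigma\na_vh)\\
=S_0+S_1+\na_v\cdot(R+\tilde R)
+\sum_{l'\ne k}y_{l'}(t)e^{-il'\cdot vt}\Psi_{l'}(t,v),
\end{multline*}
where $\tilde R=0$ unless $I\subset[0,t_0]$. If $[\varphi]\le1$, then
\[
\int h\,e^{il\cdot vt}\varphi\,dv
=O_1(t)+O_2(t)+\sum_{l'\ne k}\int_{t_1}^tN_{l'}(t,t')y_{l'}(t')\,dt',
\]
where
\begin{align}
\|O_1\|_{L^1}&\lesssim\jb l\,\nu^{-5/16}\|\tilde R\|_{1,18},\label{a1}\\
|k-l|^{1/2}\|O_2\|_{L^2}&\lesssim|h(t_1)|_{18}+\|S_0\|_{1,18}
+\nu^{-1/2}\|R\|_{2,18}\notag\\
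&\qquad+\nu^{-1/6}\|(S_1,\nu h,\nu\na_vh)\|_{2,18},\label{a2}\\
|N_{l'}(t,t')|&\lesssim\jb{(k-l)t-(k-l')t'}^{-2}
\|\jb v^{18}\Psi_{l'}(t')\|_{H^2_v}.\label{a3}
\end{align}
\end{lemma}

\begin{proof}
For $t_1\le t'\le t$ set $\xi(t,t')=k(t-t')-lt$ and
\begin{gather*}
\theta=\nu\int_{t'}^t|\xi(t,\tau)|^2d\tau,\qquad
a=\varphi(t,v)\exp\Big(-\nu\int_{t'}^t\sigma(v)\xi(t,\tau)\cdot\xi(t,\tau)\,d\tau\Big),\\
\Theta(t,t',v)=a\,e^{-i\xi\cdot v}\exp\Big(-iqk\cdot\int_{t'}^tw\Big).
\end{gather*}
Note that
\begin{equation}\label{theta}
\theta\ge\nu|k|^2(t-t')^3/12,\qquad\pa_{t'}\theta=-\nu|\xi|^2 .
\end{equation}
All derivatives of $\sigma$ are bounded, and $\sigma\ge\kappa\jb v^{-3}$.
Therefore, for $|\be|\le4$,
\begin{equation}\label{amp}
|\pa_v^\be a|\lesssim\jb v(1+\theta)^4e^{-\kappa\theta\jb v^{-3}}
\lesssim\jb v^{16}(1+\theta)^{-1}.
\end{equation}
Call a function an \emph{amplitude} if it obeys the last bound for
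$|\be|\le2$.

We have $\Theta(t,t)=e^{il\cdot vt}\varphi$ and
$\pa_{t'}\Theta=(ik\cdot(v+qw)+\nu\sigma\xi\cdot\xi)\Theta$. Writing $\Sigma$
for the right side of the equation for $h$, we obtain
\begin{multline}\label{rep}
\int h(t)e^{il\cdot vt}\varphi\,dv=\int h(t_1)\Theta(t,t_1)\,dv
+\int_{t_1}^t\!\int\Sigma\,\Theta\,dvdt'\\
+\nu\int_{t_1}^t\!\int h\,\{\na\cdot(\sigma\na\Theta)+\sigma\xi\cdot\xi\,\Theta\}\,dvdt'.
\end{multline}
With $c=2\sigma\na a+a\,\na\cdot\sigma$, the braces equal
$c\cdot\na e^{-i\xi\cdot v}+e^{-i\xi\cdot v}\na\cdot(\sigma\na a)$, up to a
factor of modulus one that is independent of $v$. After one integration by
parts, the last term of \eqref{rep} pairs $\nu h$ and $\nu\na h$ with
$e^{-i\xi\cdot v}$ times amplitudes.

Fix $t'$ and an amplitude $\tilde a$, and let
$u_t=\jb v^{-18}(1+\theta)\tilde a\,e^{-i\xi\cdot v}$. Since
$\xi(t,t')-\xi(\tilde t,t')=(k-l)(t-\tilde t)$, two integrations by parts give
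$|(u_t,u_{\tilde t})_{L^2_v}|\lesssim\jb{(k-l)(t-\tilde t)}^{-2}$. By the $TT^*$
argument, every function $f(v)$ satisfies
\begin{equation}\label{orth}
\int_{t'}^{t_2}(1+\theta)^2\Big|\int f\tilde a\,e^{-i\xi\cdot v}dv\Big|^2dt
\lesssim|k-l|^{-1}|f|_{18}^2 .
\end{equation}

Let $O_1$ be the contribution of $\tilde R$ to \eqref{rep}. Let $O_2$ collect
all other terms except those containing $y_{l'}$. For $h(t_1)$ and $S_0$, use
\eqref{orth} and Minkowski's inequality. For $S_1$, $\nu h$, $\nu\na h$ and
$R$, first apply the Cauchy-Schwarz inequality in $t'$, and then \eqref{orth}.
Moving the divergence from $R$ to $\Theta$ costs a factor $\jb\xi$. By
\eqref{theta},
\[
\int_{t_1}^t\frac{dt'}{(1+\theta)^2}\lesssim\nu^{-1/3},\qquad
\int_{t_1}^t\frac{|\xi|^2\,dt'}{(1+\theta)^2}\le\nu^{-1}.
\]
This proves \eqref{a2}.

For $O_1$ apply the Cauchy-Schwarz inequality in $t$ instead. When
$I\subset[0,t_0]$,
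\[
\int_{t'}^{t_2}\frac{\jb\xi^2\,dt}{(1+\theta)^2}
\lesssim\min(|k|^2t_0^3,\nu^{-1})+\jb l^2t_0^3
\lesssim\jb l^2|k-l|\,\nu^{-5/8},
\]
where the minimum was bounded by the geometric mean. Together with
\eqref{orth} this gives \eqref{a1}.

Finally,
\begin{equation}\label{kernel}
N_{l'}(t,t')=\int\Psi_{l'}(t')\,e^{-il'\cdot vt'}\Theta(t,t')\,dv .
\end{equation}
The frequency of the integrand is $\xi+l't'=(k-l)t-(k-l')t'$. Thus \eqref{a3}
follows from \eqref{amp} and two integrations by parts.
\end{proof}

By Schur's test, \eqref{a3} gives the gain of one derivative:
\begin{multline}\label{schur}
|k-l|^{1/2}\Big\|\int_{t_1}^tN_{l'}y_{l'}\,dt'\Big\|_{L^2}\\
\lesssim|k-l'|^{-1/2}\|y_{l'}\|_{L^2}\sup_t\|\jb v^{18}\Psi_{l'}\|_{H^2_v}.
\end{multline}

\subsection{Damping of the electromagnetic field}

Fix $k\ne0$. Put
\[
\gamma(\tau)=2e^{-|k|^2\tau^2/2},\qquad
\Gamma(\tau)=(I-\tau^2k\otimes k)\gamma(\tau),
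\]
and let $*$ denote convolution in time starting at $t_1$.

\begin{lemma}\label{field}
Let $E(t),B(t)\in\mathbb C^3$ satisfy $k\cdot B=0$ and
\[
E'-ik\times B+\Gamma*E=J_1,\quad B'+ik\times E=J_2,\quad
ik\cdot(E+(\tau\gamma)*E)=J_3 .
\]
Then
$\|(E,B)\|_{[k]}\lesssim\sR:=|(E,B)(t_1)|+\sum_{i=1}^3\|J_i\|_{(k)}$.
\end{lemma}

\begin{proof}
We may take $t_1=0$. It suffices to show that
$\|(E,B)\|_{L^2}\lesssim|k|^{1/2}\sR$. Indeed,
$\|\Gamma\|_{L^1}\lesssim|k|^{-1}$, so the $L^\infty$ bound then follows from
the energy identity and \eqref{dual}. The equations are causal, so in each
part below we may extend the sources by zero and take the Laplace transform,
denoted by a hat.

\emph{Longitudinal part.} Let $E_\parallel=k\cdot E/|k|$ and
$y=E_\parallel+(\tau\gamma)*E_\parallel$. Since
$(\tau\gamma)'=(1-|k|^2\tau^2)\gamma$, we have $y'=k\cdot J_1/|k|$. We also
have $y=J_3/(i|k|)$. Thus $y'+y$ is $O(\sR)$ in $L^1+L^2$, and
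$\|y\|_{L^2}\lesssim\sR$. Now
\[
\widehat{\tau\gamma}(\lambda)=2|k|^{-2}Z_1(\lambda/|k|),\qquad
Z_p(\zeta)=\int_0^\infty\tau^pe^{-\zeta\tau-\tau^2/2}d\tau .
\]
On ${\rm Re}\,\zeta\ge0$ we have $|Z_1|\le1$, and $Z_1\to0$ at infinity.
Moreover $Z_1(0)=1$ and ${\rm Im}\,Z_1(iu)=-\sqrt{\pi/2}\,ue^{-u^2/2}$. By the
argument principle, $Z_1$ takes no negative real value in this half-plane.
Hence $|1+\widehat{\tau\gamma}|\ge\kappa$ there, uniformly in $k$. This is the
Penrose condition, and it gives $\|E_\parallel\|_{L^2}\lesssim\sR$.

\emph{Transverse part.} The inverse of the transformed system has the
denominator
\[
D(\lambda)=\lambda^2+\lambda\hat\gamma(\lambda)+|k|^2,\qquad
\hat\gamma(\lambda)=2\int\frac{\mu\,dv}{\lambda+ik\cdot v},
\]
and numerators of size $O(|\lambda|+|k|)$. For ${\rm Re}\,\lambda>0$ we have
${\rm Re}(D/\lambda)>0$. On the imaginary axis,
\[
D(i|k|u)=|k|^2(1-u^2)+2iuZ_0(iu),\qquad{\rm Im}\,D=\sqrt{2\pi}\,ue^{-u^2/2},
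\]
and $uZ_0(iu)$ is bounded. We claim that $|D|\gtrsim1+|k|^2|1-u^2|$. This is
clear when $|k|^2|1-u^2|$ is large. Otherwise $u$ is bounded, and we use
${\rm Re}\,D\ge1/2$ for small $|u|$ and the imaginary part for the remaining
$u$.

The inverse is therefore analytic in the right half-plane, continuous up to
the boundary, and $O(1/|\lambda|)$ at infinity. On the boundary it is at most
\[
\frac{C|k|\jb u}{1+|k|^2|1-u^2|}.
\]
So its Hardy norms in $H^\infty$ and $H^2$ are $O(|k|)$ and $O(|k|^{1/2})$. By
the Paley-Wiener theorem, $L^2$ sources are mapped to $L^2$ with norm
$O(|k|)$. Data and $L^1$ sources are mapped to $L^2$ with norm $O(|k|^{1/2})$.
This is the required bound.
\end{proof}

\subsection{Stability around a phase-mixed state}

\begin{theorem}\label{stab}
For $m\ge21$ there are $n$ and $\delta>0$ such that the following holds for
small $\nu$. Let $U_1,U_2$ satisfy
\begin{equation}\label{H1}
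\sup_{t,x}|g_1|_4+\int_I\|K_1\|_{L^\infty_x}dt\le\nu^{1/3},\qquad
\|g_2\|_{X_n}\le\delta\nu^{1/3},
\end{equation}
and assume one of the conditions
\[
{\rm(A)}\quad I\subset[0,t_0],\qquad\qquad
{\rm(B)}\quad\sup_{t,x}|K_1|\le\nu^{4/3}.
\]
Let $V=(h,K,z)$, with $\tn V_m<\infty$, solve \eqref{L} with kinetic source
\[
\CN(U_1,V)+\CN(V,U_2)+S .
\]
Then $\tn V_m\lesssim\nu^{-1/6}\sR$, where
\[
\sR=\|h(t_1)\|_m+\|K(t_1)\|_{L^2}+|z(t_1)|
+\|S\|_{\CS_m}+\|J\|_{\CJ}+\nu^{-1/2}\|r\|_{L^2}.
\]
If $U_1=U_2=0$, then $\tn V_m\lesssim\sR$.
\end{theorem}

\begin{proof}
Write $\sH=\|h\|_{\CE_m}$, $\sK=\|K\|_{\CK}$ and $K^\flat=K_1+(\nu w,0)$. Set
\[
(\eta,\Lambda)=(\nu^{1/48},1)\ \text{ in case (A)},\qquad
(\eta,\Lambda)=(\nu^{1/3},\nu^{-1/6})\ \text{ in case (B)}.
\]
If $U_1=U_2=0$, we use case (B) but take $\Lambda=1$. In all cases
$\eta\Lambda\le\nu^{1/48}$.

\medskip\noindent{\bf Step 1. The force term.}
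The $k$th mode of $q\sF[K]\cdot\na_v(M+g_2)$ has the form
\begin{equation}\label{force}
\sum_{l\ne k}K_{k-l}(t)\cdot e^{-il\cdot vt}\Psi_l(t,v),\qquad
\Psi_l=\mathbf 1_{l=0}\Psi^M+\Psi^g_l .
\end{equation}
Here $\Psi^M$ comes from $M$. The function $\Psi^g_l$ is a polynomial of
degree at most one in $v+qw$ times $(\na_v-ilt)(e^{il\cdot vt}g_{2,l})$. We
have
\[
\pa_v^\be(e^{il\cdot vt}g_{2,l})=e^{il\cdot vt}(Y^\be g_2)_l,\qquad
t\le\nu^{-1/3}\jb{\nu^{1/3}t}.
\]
For $n$ large in terms of $m$, \eqref{H1} and Sobolev embedding give
\begin{equation}\label{Psi}
\sum_l\jb l\sum_{|\be|\le4}\sup_{t,v}\jb v^{2m}|\pa_v^\be\Psi_l^g|\lesssim\delta .
\end{equation}
The same sum for $\Psi_l$ is $O(1)$. For $l\ne0$ we also have
\[
|\Psi_l^g(t)|_m\lesssim\nu^{1/3}\jb t\jb{\nu^{1/3}t}^{-2}\jb l^{-4}.
\]
The time factor has $L^2$ norm $O(\nu^{-1/6})$ on $[0,\infty)$ and $O(1)$ on
$[0,t_0]$. Consequently
\begin{equation}\label{force0}
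\big\|\,\overline{\sF[K]\cdot\na_v(M+g_2)}\,\big\|_{1,m}\lesssim\Lambda\sK .
\end{equation}

\medskip\noindent{\bf Step 2. Velocity averages.}
For $k\ne0$ the terms containing $P$ or $\psi$ are absent. Thus $h_k$ solves
the equation of Lemma \ref{avg}. Its right side is the negative of
\eqref{force} plus the $k$th mode of $S+\Sigma+\na_v\cdot(R_1+R_2)$, where
\begin{gather*}
\Sigma=-2\nu\na_v\cdot(b[\mu]h)+\nu\CQ(h,M),\qquad R_2=-q\sF[K^\flat]h,\\
\na_v\cdot R_1=\nu\{\CQ(M+g_1,h)-2Q(\mu,h)\}+\nu\CQ(h,g_2).
\end{gather*}
Lemma \ref{coll}, \eqref{H0} and \eqref{H1} yield
\begin{equation}\label{flux}
\|\Sigma\|_{2,18}\lesssim\nu^{1/2}\sH,\qquad
\|R_1\|_{2,18}\lesssim\nu^{5/6}\sH,\qquad
\|R_2\|_{1,18}\lesssim\nu^{1/3}\sH .
\end{equation}
For $\CQ(h,g_2)$ we placed $h$ in $L^\infty_tL^2_x$ and $g_2$ in
$L^2_tL^\infty_x$. In case (B) we also have
$\|R_2\|_{2,18}\lesssim\nu^{5/6}\sH$. We treat $R_2$ as $\tilde R$ in case (A),
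and as part of $R$ in case (B).

Let $O_{k,l}=\int h_ke^{il\cdot vt}\varphi\,dv$. Sum \eqref{a1}, \eqref{a2} and
\eqref{schur} in $\ell^2_k$, using Minkowski's and Young's inequalities. Since
$\frac13-\frac5{16}=\frac1{48}$, we obtain
\begin{equation}\label{obs}
\Big(\sum_{k\ne0,l}\|O_{k,l}\|_{(k-l)}^2\Big)^{1/2}
\lesssim\jb l[\varphi]\,(\sR+\eta\sH+\sK).
\end{equation}
The term $\sK$ comes only from \eqref{force}, and by \eqref{Psi} the part due
to $g_2$ is $O(\delta\sK)$. In case (B) there is no $L^1_t$ part, so
\eqref{obs} bounds the $L^2_t$ norms as well.

\medskip\noindent{\bf Step 3. The field.}
Take $l=0$, and $\varphi=1$ or $\varphi=v+qw$. We identify the contribution of
$\Psi^M$. By \eqref{schur}, replacing $M$ by $\mu$ and $w$ by $0$ in $\Psi^M$
and in $\varphi$ costs $O(\nu^{1/3}\sK)$. The source then becomes
$qK_k^E\cdot v\mu$. With $\tau=t-t'$, its kernel \eqref{kernel} is
\[
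q\int\varphi\,v\mu\,e^{-ik\cdot v\tau}
\exp\Big(-iqk\cdot\int_{t'}^tw-\frac{\nu\tau^3}3\sigma k\cdot k\Big)dv .
\]
The last exponential minus one, and its $v$-derivatives of order at most five,
are $O(\nu^{1/3}\jb{k\tau}^3\jb v^C)$. After five integrations by parts, we see
that replacing this exponential by one changes the kernel by
$O(\nu^{1/3}\jb{k\tau}^{-2})$. This again costs $O(\nu^{1/3}\sK)$. Computing
the Gaussian integrals and summing over the species,
\[
\rho[h]_k=-(\tau\gamma)*(ik\cdot K^E_k)+\tilde\rho_k,\qquad
j[h]_k=\Gamma*K^E_k+\tilde j_k,
\]
where
$\|(\tilde\rho,\tilde j)\|_{\CJ}\lesssim\sR+\eta\sH+(\delta+\nu^{1/3})\sK$.
For small $\delta$ and $\nu$, Lemma \ref{field} gives
\begin{equation}\label{Kest}
\sK\lesssim\sR+\eta\sH .
\end{equation}

\medskip\noindent{\bf Step 4. Lower-order terms.}
We show that, for any fixed $\eps'>0$ and small $\nu$,
\begin{equation}\label{low}
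\nu^{1/2}\big(\|h\|_{2,0}+\|z\|_{L^2}\big)\le\eps'\sH+C(\sR+\Lambda\sK).
\end{equation}
In case (A), the identity for $2|z_1|^2+|z_2|^2$ gives
\begin{equation}\label{zA}
\|z\|_{L^\infty}\lesssim\sR+t_0\sH .
\end{equation}
Then \eqref{low} follows from $\nu^{1/2}t_0^{3/2}=\nu^{3/8}$.

In case (B), average the equation in $x$. We have $P\CL\bar h=0$, $P\psi^0=0$
and $\overline{j[h]}=j_0[\bar h]$. So $(\bar h,z)$ solves the system of
Lemma \ref{mean}. The source is $\bar S$ plus $I-P$ applied to the average of
\begin{multline}\label{meansrc}
\na_v\cdot(R_1+R_2)+\nu\{\CQ(h,M)-Q(h_++h_-,\mu)\}\\
+\nu z_1\cdot(\psi-\psi^0)-q\sF[K]\cdot\na_vg_2 .
\end{multline}
For the braces use \eqref{c1} and
$|h(\cdot\pm2w)-h|_4\lesssim|w||\na_vh|_4$. With Step 2 and \eqref{force0}, the
source has $\CS_6$ norm at most
$C(\sR+\nu^{1/3}(\sH+\|z\|_{\CZ})+\Lambda\sK)$. Hence
\begin{equation}\label{zB}
\nu^{1/2}\|\bar h\|_{2,0}+\|z\|_{\CZ}\lesssim\sR+\nu^{1/3}\sH+\Lambda\sK .
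\end{equation}
The norm $|\cdot|_{D,m}$ embeds compactly in $L^2_v$. So there are finitely
many $\varphi_i\in C_c^\infty$, depending on $\eps'$ and $m$, such that
\[
|f|_0\le\frac{\eps'}2|f|_{D,m}+\sum_i\Big|\int f\varphi_i\,dv\Big| .
\]
Apply this to $h_{\ne}$. By \eqref{obs} with $l=0$, the sum contributes at most
$C_{\eps'}\nu^{1/2}(\sR+\sH+\sK)$ to the left side of \eqref{low}. This proves
\eqref{low}.

\medskip\noindent{\bf Step 5. The energy estimate.}
Test the kinetic equation with $\jb v^{2m}h$. By Lemma \ref{coll}, the terms
$\nu\CQ(M+g_1,h)+\nu\CQ(h,M)$ give at most
$-\kappa\nu\|h\|_{D,m}^2+C\nu\|h\|_0^2$. After integration in time, the other
terms are bounded as follows.
\begin{itemize}
\item The terms $S$, $\nu z_1\cdot\psi$ and $\nu\CQ(h,g_2)$ give
$C(\sR+\nu^{1/2}\|z\|_{L^2}+\nu^{1/3}\sH)\sH$, by \eqref{dual} and \eqref{c1}.
\item The term $\sF[K^\flat]\cdot\na_vh$ gives $C\nu^{1/3}\sH^2$. Indeed, the
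force is divergence free in $v$, and its growing part is orthogonal to $v$.
\item The terms containing $P$ amount to $P$ applied to \eqref{meansrc}. By
\eqref{flux} and \eqref{force0}, in both cases they give
$C(\nu^{1/3}\sH+\nu^{1/2}\|z\|_{L^2}+\Lambda\sK)\sH$.
\item The mode $k=0$ of \eqref{force} gives $C\Lambda\sK\sH$.
\item The other modes of \eqref{force} give at most
$\sum_l\sum_{k\ne0,l}\int|K_{k-l}||O_{k,l}|\,dt$, where $\varphi$ is
$\jb v^{2m}$ times the complex conjugate of $\Psi_l$. By \eqref{dual},
\eqref{obs} and \eqref{Psi}, this is at most $C\sK(\sR+\eta\sH+\sK)$.
\end{itemize}
Using \eqref{low} with $\eps'$ small, we conclude that
$\sH\lesssim\sR+\Lambda\sK$. Since $\eta\Lambda$ is small, \eqref{Kest} now
gives $\sK\lesssim\sR$ and $\sH\lesssim\Lambda\sR$. The bound for $z$ follows
from \eqref{zA} or \eqref{zB}.
\end{proof}

\subsection{Decay with loss of regularity}

We next consider \eqref{L} on $[0,T]$ with $J=0$, $r=0$, and a source
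satisfying $\int S_q\,dv=0$ and $PS=0$. For each $k$ this is a linear parabolic
equation in $v$ coupled to ordinary differential equations. By
Lemma \ref{coll} and Galerkin approximation it has a unique solution.
Regularity in $v$ propagates on bounded intervals by difference quotients, and
the last line of \eqref{L} propagates from the data. Put
\[
\|U(0)\|_{(n)}=\sum_{|\al|+|\be|\le n}\|\pa^\al\pa_v^\be g(0)\|_n
+\|K(0)\|_{H^n}+|z(0)| .
\]

\begin{theorem}\label{decay}
For every $n$ there is $n'$ such that, for small $\nu$, this solution satisfies
\[
\|U\|_{X_n}\lesssim\|U(0)\|_{(n')}+\|S\|_{X'_{n'}}.
\]
\end{theorem}

\begin{proof}
The system is diagonal in $k$, so we work with one pair of modes $\pm k$. Call
a quantity \emph{controlled} if it is bounded by a power of $\jb k$ times the
norms of these modes of $U(0)$ and $S$, for some $n'$. It suffices to control
each term of $\|U\|_{X_n}$ and then sum over $k$. We use Theorem \ref{stab} with
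$U_1=U_2=0$.

\medskip\noindent{\bf Step 1. Commutation.}
For $|\be|=p\ge1$ set $U^\be=(Y^\be g,(t\na_x)^\be K,0)$, and let $U^\be=U$ for
$\be=0$. The operator $Y$ commutes with $\pa_t+(v+qw)\cdot\na_x$ and with
$w\cdot\na_v$, and it obeys the Leibniz rule on $\CQ$. Integration by parts in
$v$ gives $PY^\be g=0$ and
\[
\rho[Y^\be g]=(t\na_x)^\be\rho[g],\qquad
j_i[Y^\be g]=(t\na_x)^\be j_i[g]-\be_i(t\na_x)^{\be-e_i}\rho[g].
\]
In particular $\overline{j[Y^\be g]}=0$ for $\be\ne0$. Recall also that
$\rho[g]=\na_x\cdot K^E$. It follows that $U^\be$ solves \eqref{L} with $r=0$,
with a Maxwell source $J^\be$, and with kinetic source
$Y^\be S+S_0^\be+S_1^\be+\na_v\cdot R^\be$, where
\begin{align}
|S^\be_{0,k}|_m+|J^\be_k|&\lesssim|k|^p\jb t^{p-1}|K_k|,\label{com1}\\
|(S^\be_1,R^\be)_k|_{m+3/2}&\lesssim
\nu\sum_{|\be'|<p}|(Y^{\be'}g)_k|_{D,m+3}+\nu\mathbf 1_{k=0}|z| .\label{com2}
\end{align}
Here $S_0^\be$ collects the terms of $Y^\be(\sF[K]\cdot\na_vM)$ with at least
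one derivative in $v$. The terms in \eqref{com2} are those in which a
derivative falls on $M$ in $\CQ$ or on $\psi$, together with the commutator
with $P$. That commutator involves only the six moments of the
undifferentiated braces in \eqref{L}.

\medskip\noindent{\bf Step 2. Landau damping.}
We show by induction on $p$ that $\tn{U^\be}_m$ is controlled for each
$m\ge21$. The case $p=0$ is Theorem \ref{stab}. For $p\ge1$, the sources
\eqref{com2} are controlled by the induction hypothesis with weight $m+3$. We
place \eqref{com1} in $L^1_t$ and use, for $L\ge1$,
\[
\int\jb t^{p-1}|K_k|\,dt\le L^{-1/2}\|\jb t^pK_k\|_{L^2}
+L^{1/2}\|\jb t^{p-1}K_k\|_{L^2}.
\]
The sum $\sum_{|\be|=p}\tn{U^\be}_m$ dominates $|k|^{p-1/2}\|t^pK_k\|_{L^2}$.
Taking $L=C|k|$ with $C$ large, we absorb the first term up to a controlled
quantity. The second term is controlled by induction. In particular,
$\|\jb t^pK_k\|_{[k]}$ is controlled for every $p$.

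\medskip\noindent{\bf Step 3. Collisional decay.}
On our modes $\omega$ is a scalar function of $t$. We control
$\tn{\omega^iU^\be}_m$ by induction on $i$ and, for fixed $i$, on $|\be|$. All
sources containing $K$ are controlled in $L^1_t$ by Step 2. The sources
\eqref{com2}, multiplied by $\omega^i$, are controlled by induction on $|\be|$.
There remain $(\omega^i)'Y^\be g$ and $(\omega^i)'z$.

For $k=0$ we have $|(\omega^i)'|\lesssim\nu\omega^{i-1}$. These sources are
then bounded by $\tn{\omega^{i-1}U^\be}_{m+3}$.

For $k\ne0$ we have $|(\omega^i)'|\lesssim\nu^{1/3}\omega^{i-1}$. Let
$f=(Y^\be g)_k$. On $t\le\nu^{-1/3}$ we place the source in $L^1_t$. On
$t\ge\nu^{-1/3}$ we use
\[
f=\frac{k\cdot(Yf-\na_vf)}{\sqrt{-1}\,|k|^2t}.
\]
This writes the source as $S_1+\na_v\cdot R$, with
$|S_1|+|R|\lesssim\nu^{1/3}t^{-1}\omega^{i-1}(|f|+|Yf|)$. Apply the identity
once more, to $f$ and to $Yf$. Since $\nu^{1/3}t^{-2}\le\nu$,
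\[
|(S_1,R)|_{m+3/2}\lesssim\nu\,\omega^{i-1}\sum_{|\be'|\le2}|Y^{\be'}f|_{D,m+3}.
\]
This source is controlled by the case $i-1$.
\end{proof}

\section{Global a priori estimates}\label{s4}

Fix $s\ge4$, and set $m_p=21+s+4(2s-p)$ for $0\le p\le2s$. If
$\al=\al'+\al''$ with $\al'\ne0$ and $|\al|\le2s$, then
\begin{equation}\label{prod}
\big\||\pa^{\al'}f|\,|\pa^{\al''}g|\big\|_{L^2_x}
\lesssim\|f\|_{H^{2s}_x}\|g\|_{H^{|\al|-1}_x},
\end{equation}
also for functions with values in Hilbert spaces. Indeed, if $|\al'|\le2s-2$
we place the first factor in $L^\infty_x$. Otherwise $|\al''|+2\le|\al|-1$, and
we place the second factor in $L^\infty_x$.

\subsection{Local solutions}

\begin{lemma}\label{local}
There is $c_0>0$, and for each $\nu\in(0,1]$ a time $T_\nu>0$, such that
admissible data with
\[
\sum_{|\al|\le2s}\|\pa^\al(F_0-\mu)\|_{m_{|\al|}}+\|(E_0,B_0)\|_{H^{2s}}\le c_0
\]
give a unique solution on $[0,T_\nu]$ in the following class:
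$(E,B)\in C_tH^{2s}$ and, for $|\al|\le2s$, $\pa^\al(F-\mu)$ belongs to
$\CE_{m_{|\al|}}$ and is continuous in $\|\cdot\|_{m_{|\al|}}$. The solution is
nonnegative and obeys the conservation laws.
\end{lemma}

\begin{proof}
Given $(f,E,B)$ in a ball of radius $Cc_0$ of this class, solve the linear
equations
\begin{multline*}
\pa_t\tilde f_q+v\cdot\na_x\tilde f_q+q(E+v\times B)\cdot\na_v\tilde f_q
-\nu Q(2\mu+f_++f_-,\tilde f_q)\\
=\nu Q(f_++f_-,\mu)+qE\cdot v\mu,
\end{multline*}
and the two Maxwell evolution equations with the current of $f$. For small
$c_0$, \eqref{c2} and \eqref{c3} give coercivity up to $C\nu\|\tilde f\|_0^2$.
By \eqref{c1}, \eqref{prod} and $m_{p-1}=m_p+4$, the collision commutators in
the equation for $\pa^\al\tilde f$ have $\CS_{m_{|\al|}}$ norm $O(c_0)$ times
the norm of $\tilde f$. The force commutators, written as divergences in $v$,
carry the factor $(T_\nu/\nu)^{1/2}$. All other terms carry the factor $T_\nu$.
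Thus the ball is preserved for small $T_\nu$.

The same bounds, with the known solution placed in $L^\infty_x$, give a
contraction in $\CE_6\times L^\infty_tL^2_x$ and uniqueness. Continuity in time
follows from the energy identity. The Gauss laws propagate by the continuity
equation, and the weights suffice to justify the conservation laws. Testing
the equation for $F_q$ with $\jb v^{12}\min(F_q,0)$ and using \eqref{c2},
\eqref{c3} and Gronwall's inequality gives $F_q\ge0$.
\end{proof}

\subsection{The approximate solution}

Let $U=(g,K,z)$ come from a solution of \eqref{VML} on $[0,T]$ in this class,
and suppose that \eqref{H0} holds. For every $n$ there is $n'$ such that
\begin{equation}\label{bil}
\|\CN(U_1,U_2)\|_{X'_n}\lesssim\|U_1\|_{X_{n'}}\|U_2\|_{X_{n'}} .
\end{equation}
For the collision term, use the Leibniz rule, \eqref{c1} and Sobolev embedding
in $x$, with $g_1$ in $L^\infty_t$ and $g_2$ in the dissipation norm. A nonzero
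mode of the product contains a nonzero mode of one factor, which carries the
weight $\jb{\nu^{1/3}t}^n$. The weight $\jb{\nu t}^n$ can be put on either
factor. For the force term, write $\na_v=Y-t\na_x$. All powers of $t$,
including $\omega^n$, are then bounded by $\jb t^{2n+1}$ and are absorbed by
$K_1$ in $L^1_t$. The bounds for $P$ in Section \ref{s2} finish the proof of
\eqref{bil}.

Let $U^{(0)}=0$. Let $U^{(i+1)}$ solve \eqref{L} with datum $U(0)$, with $J=0$,
$r=0$, and with source $\CN(U^{(i)},U^{(i)})$. The coefficients $w$ and $M$ are
those of the true solution. Define
\[
e_s=2(2s+1)^2+2s,\qquad d=3(e_s+2),\qquad U^a=U^{(d)} .
\]
Fix $n\ge m_0+2s+6$, large enough for Theorem \ref{stab} with all the weights
$m_p$. We have $\|U(0)\|_{(N)}\lesssim\eps$. Theorem \ref{decay} and
\eqref{bil} show inductively that $U^{(i+1)}-U^{(i)}=O(\eps^{i+1})$, with a
finite loss in the index at each step. Hence, for $N$ large in terms of $s$,
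\begin{equation}\label{app}
\|U^a\|_{X_n}\lesssim\eps,\qquad\|\CR\|_{X'_n}\lesssim\eps^{d+1},
\end{equation}
where $\CR=\CN(U^{(d)},U^{(d)})-\CN(U^{(d-1)},U^{(d-1)})$. The construction is
causal, so $U^a(t)$ does not depend on $T$.

\subsection{Bound of the remainder}

The difference $V=U-U^a=(h,K^V,z^V)$ has zero initial data. It solves
\eqref{L} with $J=0$, $r=0$ and source
\[
\CN(U,V)+\CN(V,U^a)+\CR .
\]
Define, with norms taken over $[0,T]$,
\[
X(T)=\sum_{i+|\al|\le2s}\tn{t^i\pa^\al V}_{m_{i+|\al|}} .
\]

\begin{lemma}\label{rem}
Let $\eps_0$ and $\nu_0$ be small. If \eqref{H0} holds on $[0,T]$ and
$X(T)\le\nu^2$, then $X(T)\lesssim\eps\nu^2$.
\end{lemma}

\begin{proof}
By \eqref{app} and the assumption on $X$,
\[
\|\jb v^4g\|_{H^{2s}_xL^2_v}+\|K\|_{H^{2s}}\lesssim\eps+\nu^2,\qquad
\|K(t)\|_{L^\infty}\lesssim\eps\jb t^{-n}+\nu^2\jb t^{-2}.
\]
So \eqref{H1} holds with $U_1=U$ and $U_2=U^a$. Since $t_0^{-n}\le\nu$,
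condition (B) holds for $t\ge t_0$. Applying Theorem \ref{stab} before and
after $t_0$, we may use its conclusion on $[0,T]$ with the factor $\nu^{-1/3}$.

We apply it to $t^i\pa^\al V$ with $m=m_{i+|\al|}$, ordering the pairs
$(i,|\al|)$ lexicographically. Let $X_-$ be the sum of the terms of $X$ that
precede the current pair. There are four kinds of sources.

\emph{(i) The residual.} By \eqref{app},
$\|t^i\pa^\al\CR\|_{\CS_m}\lesssim\nu^{-2s}\eps^{d+1}$.

\emph{(ii) The term $it^{i-1}\pa^\al V$.} Its components obey
\begin{gather*}
\|t^{i-1}\pa^\al h\|_{\CS_m}\le\nu^{-1}\|t^{i-1}\pa^\al h\|_{\CE_{m+3}},\qquad
\|t^{i-1}\pa^\al K^V\|_{\CJ}\lesssim\|t^{i-1}\na_x\pa^\al K^V\|_{\CK},\\
\nu^{-1/2}\|t^{i-1}z^V\|_{L^2}\le\nu^{-1}\|t^{i-1}z^V\|_{\CZ}.
\end{gather*}
Each is $O(\nu^{-1}X_-)$.

\emph{(iii) The terms $\CN(\pa^{\al'}U,t^i\pa^{\al''}V)$ with $\al'\ne0$.} By
\eqref{c1}, these equal $(I-P)\na_v\cdot R$ with
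\[
|R|_{m+3/2}\lesssim\big(\nu|\pa^{\al'}g|_4+|\pa^{\al'}K|\big)
|t^i\pa^{\al''}h|_{D,m+4}.
\]
The four extra weights cover the growth of the magnetic force. By
\eqref{prod}, the $\CS_m$ norm is $O(\nu^{-1}X_-)$.

\emph{(iv) The terms $\CN(t^i\pa^{\al''}V,\pa^{\al'}U^a)$ with $\al'\ne0$.} Use
the same flux bound, with $V$ in $L^\infty_tL^2_x$ and the dissipation norm of
$U^a$ in $L^2_tL^\infty_x$. The $\CS_m$ norm is again $O(\nu^{-1}X_-)$.

Therefore
\[
\tn{t^i\pa^\al V}_m\lesssim\nu^{-2}\big(X_-+\nu^{-2s}\eps^{d+1}\big).
\]
There are at most $(2s+1)^2$ pairs, so $X(T)\lesssim\nu^{-e_s}\eps^{d+1}$.
Finally, $\eps^d\le\nu^{d/3}=\nu^{e_s+2}$.
\end{proof}

\subsection{Global existence}

\begin{proof}[Proof of Theorem \ref{main}]
Consider the times $T$ such that the solution exists on $[0,T]$ in the class of
Lemma \ref{local}, \eqref{H0} holds there, and $X(T)\le\nu^2$. All small $T$
qualify. For any such $T$, \eqref{app} and Lemma \ref{rem} give, on $[0,T]$,
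\begin{equation}\label{fin}
\begin{gathered}
\|K\|_{H^s}\lesssim\eps\jb t^{-s},\qquad
\|\jb v^sg_{\ne}\|_{H^s_xL^2_v}\lesssim\eps\jb{\nu^{1/3}t}^{-s},\\
|\bar g|_s+|w|+|\bar E|\lesssim\eps\jb{\nu t}^{-s}.
\end{gathered}
\end{equation}
Conservation of momentum and energy reads
\begin{align*}
2\int v(M_\infty-M)\,dv&=\int E\times B\,dx,\\
2\int|v|^2(M_\infty-M)\,dv&=\|(E,B)\|_{L^2}^2+2w\cdot\overline{j[g]}+2|w|^2 .
\end{align*}
Thus ${\rm dist}(M,M_\infty)\lesssim\eps^2\jb{\nu t}^{-2s}$. Since
${\rm dist}(M_\infty,\mu)\lesssim\eps$, the left side of \eqref{H0} is at most
$C\eps$.

For small $\eps_0$, both \eqref{H0} and $X(T)\le\nu^2$ therefore hold with half
of their right sides. Moreover, the norm of the solution in Lemma \ref{local}
stays below $C\eps\le c_0$, so the solution extends to $T+T_\nu$. The two
bootstrap quantities are continuous in $T$. Hence every $T>0$ qualifies.

Estimates \eqref{m1}--\eqref{m3} now follow from \eqref{fin}, the bound for
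$M-M_\infty$, and the identity $F_q(t,x,v)=(M+g_q)(t,x,v-qw(t))$.
\end{proof}

\end{document}
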